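\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\proofname}{\normalfont\bfseries Proof}
\renewcommand{\qedsymbol}{$\blacksquare$}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\begin{center}
{\LARGE\bf Entire curves in manifolds with\\[2mm] semiample cotangent bundle}
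\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\begin{minipage}{0.8\linewidth}\small
{\bf Abstract:}\\
The cotangent bundle of a compact complex manifold $X$ is semiample if the
symmetric differentials of some degree have no common zeros on non-zero
tangent vectors. We prove the Green--Griffiths--Lang conjecture for these
manifolds, in all dimensions: if $X$ is of general type, one proper analytic
subset contains all entire curves in $X$. This follows from a flatness theorem
for the Zariski closure of an entire curve, which needs no K\"ahler
assumption. When $X$ is projective, this closure is the image of an abelian
variety. When $X=G/\Gamma$ is any compact complex parallelizable manifold, it
is an orbit of a Lie subgroup of $G$.
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

An {\bf entire curve} in a complex manifold $X$ is a non-constant holomorphic
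map $\C\to X$. The Green--Griffiths--Lang conjecture (\cite{GG}, \cite{La})
predicts that all entire curves in a projective manifold of general type lie in
one proper algebraic subset.

Two cases are classical. If $\Omega^1_X$ is ample, there are no entire curves
(\cite{Ko}). If $\Omega^1_X$ is globally generated, $X$ is immersed in an
abelian variety, and the conjecture follows from the work of Bloch, Ochiai and
Kawamata (\cite{Bl}, \cite{Oc}, \cite{Ka1}; see also \cite{GG}). The second
case was extended to varieties of maximal Albanese dimension in \cite{NWY},
\cite{Ya}. Other results concern surfaces with $c_1^2>c_2$ (\cite{McQ}),
generic hypersurfaces of high degree (\cite{DMR}), and manifolds with
hypotheses on the fundamental group or the universal cover (\cite{BDET},
\cite{CDY}). On any manifold of general type the entire curves satisfy
algebraic differential equations (\cite{De}), but this alone does not give
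degeneracy.

The two classical cases belong to one class. Recall that $\Omega^1_X$ is
{\bf semiample} if the line bundle $\cO(1)$ on the bundle $\PP(TX)$ of tangent
lines is semiample. This holds, in particular, if some $S^m\Omega^1_X$ is
globally generated. The structure of such manifolds was studied by Fujiwara
\cite{Fu}, H\"oring \cite{Ho}, and Esposito and Mistretta \cite{EM}. As far as
we know, the conjecture was open for them, even with $S^2\Omega^1_X$ globally
generated. The difficulty is that $\cO(1)$ need not be big, and that there is
no group of translations to replace the Albanese variety. We prove:

\begin{theorem}\label{GGL}
Let $X$ be a compact complex manifold of general type with semiample cotangent
bundle. Then all entire curves in $X$ lie in one proper closed analytic subset.
\end{theorem}

We also describe the individual curves. Recall that a compact complex manifold
is {\bf parallelizable} if its holomorphic tangent bundle is trivial. These are
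the quotients $G/\Gamma$ of connected complex Lie groups by cocompact lattices
(\cite{Wa}).

\begin{theorem}\label{BO}
Let $X$ be a compact complex manifold with semiample cotangent bundle, and $Z$
the analytic Zariski closure of an entire curve in $X$.
\begin{enumerate}
\item[(a)] If $X$ is projective, $Z$ is the image of an abelian variety under
a generically finite morphism.
\item[(b)] If some $S^m\Omega^1_X$ is globally generated, $Z$ is the image of
a compact parallelizable manifold under a holomorphic immersion.
\item[(c)] If $X=G/\Gamma$ is parallelizable, $Z$ is an orbit of a connected
complex Lie subgroup of $G$.
\end{enumerate}
\end{theorem}

Part (c) is the Bloch--Ochiai theorem for an arbitrary group $G$. Subvarieties
of $G/\Gamma$ were investigated in \cite{HW} and \cite{Wi}. To the best of our
knowledge, the question answered by (c) goes back to Winkelmann \cite{Wi}, and
the answer was known only for special groups.

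Both theorems come from the next one. A {\bf model} of a compact complex
manifold $Y$ is a compact connected manifold obtained from $Y$ by finitely many
modifications and finite \'etale covers. Bundles and bundle maps are pulled
back to models without change of notation.

\begin{theorem}\label{flat}
Let $Y$ be a compact complex manifold of dimension $n$, let $E$ be a
holomorphic vector bundle on $Y$ with semiample dual, and let
$\alpha:TY\to E$ be a holomorphic bundle map, injective at a general point.
Assume that $Y$ contains a Zariski dense entire curve. Then there exist a model
$Y'$ and an $n$-dimensional space $\g\subset H^0(Y',E)$ such that
$\alpha(T_yY')=\g(y)$ for general $y\in Y'$.
\end{theorem}

\begin{corollary}\label{irreg}
Let $Y$ be a compact complex manifold, not necessarily K\"ahler, whose
holomorphic 1-forms span the cotangent space at some point. If
$h^0(\Omega^1_Y)>\dim Y$, no entire curve in $Y$ is Zariski dense.
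\end{corollary}

Part of the proof resembles an argument of Ornea, Verbitsky and Vuletescu
\cite{OVV}. They show that a minimal subvariety of an Oeljeklaus--Toma manifold
is flat. The reason is that the position of its tangent space in the ambient
tangent bundle cannot vary, since otherwise it would cut out a smaller
subvariety. We work with a family of subvarieties. Evaluating the
symmetric differentials on an entire curve $f$ gives a vector-valued entire
function $h$. We take the smallest family containing $f$ which is parametrized
by the jets of $h$. The new step shows that the Gauss map of this family is
constant along $f$; it uses Liouville's theorem for certain fibre integrals.
Minimality then makes all members of the family flat. The use of the jets of
$h$ and of the logarithmic derivative lemma comes from \cite{Bl}, \cite{Oc}.
Gauss maps were used for subvarieties of tori and of parallelizable manifolds
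in \cite{Ue}, \cite{HW}.

Section \ref{sec:semi} collects the properties of semiample bundles, and
Section \ref{sec:ex} gives examples. In Section \ref{sec:int} we construct
first integrals of meromorphic vector fields. Theorem \ref{flat} is proved in
Section \ref{sec:flat}, and the other results in Section \ref{sec:main}.

\section{Semiample bundles and their Gauss maps}\label{sec:semi}

Manifolds are connected, and a {\bf subvariety} is an irreducible closed
analytic subset. A {\bf general} point is a point outside a proper closed
analytic subset. If $f:\C\to Y$ is Zariski dense, then $f(z)$ is general for
$z$ outside a discrete set. Such a curve lifts to a Zariski dense curve in
every model of $Y$.

We use resolution of singularities freely, together with Barlet's flattening
theorem \cite{Ba} in the following form. Let $p:\cS\to B$ be a surjective
holomorphic map of compact irreducible spaces. Let $q:\cS\to Y$ be a
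holomorphic map to a compact Hermitian manifold, generically finite on the
general fibres of $p$. Then $c\mapsto q_*[p^{-1}(c)]$, defined for general $c$,
is a meromorphic map from $B$ to the cycle space of $Y$. In particular, these
cycles have bounded volume.

\begin{definition}
Let $E$ be a holomorphic vector bundle on a compact manifold $Y$. Its dual is
{\bf semiample} if for some $m\geq1$ there is a space
$V\subset H^0(Y,S^mE^*)$ such that the evaluation map
\[
\Phi:E\to V^*,\qquad \Phi(v)(\omega)=\omega(v),
\]
vanishes only on the zero section.
\end{definition}

We fix $m$ and $V$, and keep them when $E$ is pulled back. The map $\Phi$ is
homogeneous of degree $m$. Hence it is proper, and finite on each fibre $E_y$.
The duals of subbundles of $E$ and of $E^{\oplus k}$ are semiample as well.
Statements like the next lemma go back to \cite{Fu}.

\begin{lemma}\label{basic}
\begin{enumerate}
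\item[(a)] For $\xi\in H^0(Y,E)$, the function $\Phi(\xi)$ is constant. Hence
any subspace $\g\subset H^0(Y,E)$ spans a trivial subbundle
$\g\otimes\cO\subset E$.
\item[(b)] This subbundle has a holomorphic complement.
\item[(c)] A compact subvariety $Y'$ of the total space of $E$ which surjects
onto $Y$ is a finite \'etale cover of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Holomorphic functions on $Y$ are constant. So a section which vanishes at
one point vanishes everywhere.

(b) The map $\Phi:\g\to V^*$ is finite, so its differential is injective at
some $\xi\in\g$. The fibrewise derivative of $\Phi$ along the section $\xi$ is
a bundle map $E\to V^*\otimes\cO$. Its restriction to $\g\otimes\cO$ is
constant and injective. Composing with a left inverse, we get a retraction
$E\to\g\otimes\cO$.

(c) Since $\Phi$ is constant on $Y'$, the map $Y'\to Y$ is finite. The function
$\Phi(v-v')$ is locally constant on the compact space $Y'\times_YY'$, and its
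zero set is the diagonal. Thus the diagonal is open, and $Y'\to Y$ is locally
injective. A locally injective holomorphic map from a reduced space of pure
dimension $\dim Y$ to the manifold $Y$ is a local biholomorphism.
\end{proof}

Fix $k\geq1$. For $\omega_1,\dots,\omega_k\in V$ and $e_1,\dots,e_k\in E_y$,
take the resultant of the $k$ forms $\omega_i(t_1e_1+\dots+t_ke_k)$ in the
variables $t_1,\dots,t_k$. It depends only on $e_1\wedge\dots\wedge e_k$. It is
a holomorphic function on the cone of decomposable vectors in $\Lambda^kE$,
homogeneous of degree $M=m^k$. Let $\cR_k$ be the span of these functions.

On a given $k$-plane $P\subset E_y$, a general $k$-tuple in $V$ has no common
zero except $0$. So some element of $\cR_k$ is non-zero on $\Lambda^kP$.

\begin{definition}
The {\bf Gauss map} is the holomorphic map
$\gamma:\operatorname{Gr}_k(E)\to\PP(\cR_k^*)$ defined by $\cR_k$.
\end{definition}

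\begin{lemma}\label{trivial}
Let $P\subset E$ be a subbundle of rank $k$ such that $\gamma(P_y)$ does not
depend on $y$. Then $P$ becomes trivial on a finite \'etale cover of $Y$.
\end{lemma}

\begin{proof}
Let $c\in V^*$ be non-zero. The elements of $V$ vanishing at $c$ have a common
non-zero root in $P_y$ if and only if $c\in\Phi(P_y)$. Thus $c\in\Phi(P_y)$ if
and only if all $k$-tuples of these elements have zero resultant on $P_y$. So
the $k$-dimensional cone $U=\Phi(P_y)$ does not depend on $y$.

Replace $Y$ by a finite \'etale cover for which $H=H^0(Y,P)$ has the largest
possible dimension; this is at most $k$ by Lemma \ref{basic}(a). For $c\in U$,
the compact analytic set $P\cap\Phi^{-1}(c)$ has a component surjecting onto
$Y$. By Lemma \ref{basic}(c), this component is an \'etale cover. It carries a
tautological section $\xi$ of $P$ with $\Phi(\xi)=c$. By maximality, $\xi$
comes from $H$. Hence $\Phi(H)=U$ and $\dim H=k$.
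\end{proof}

\section{Examples of manifolds with many differentials}\label{sec:ex}

\begin{example}
The cotangent bundle is semiample when it is ample, and when the manifold is
parallelizable. The property passes to submanifolds, products, and finite
\'etale covers and quotients. A smooth ample hypersurface of dimension at least
two in an abelian variety is of general type, with $\cO(1)$ semiample but not
big. On a bielliptic surface $\Omega^1=\cO\oplus L$, with $L$ a non-trivial
torsion bundle. Here $\Omega^1$ is semiample, but no $S^m\Omega^1$ is globally
generated.
\end{example}

For K\"ahler manifolds, Corollary \ref{irreg} is the classical Bloch--Ochiai
theorem, and the spanning hypothesis is not needed. In general it cannot be
dropped.

\begin{example}
Let $\Gamma\subset G=\mathrm{SL}(2,\C)$ be a cocompact lattice. Let $Y$ be the
quotient of $(\C^2\setminus0)\times G/\Gamma$ by the $\C^*$-action
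\[
t\cdot(x,a\Gamma)=\big(tx,\ \operatorname{diag}(t^2,t^{-2})\,a\Gamma\big).
\]
It is a fourfold, fibred over $\PP^1$ with fibre $G/\Gamma$. The lower left
entry $\theta$ of $da\cdot a^{-1}$ is a 1-form on $G/\Gamma$. It vanishes on
the $\C^*$-orbits and is multiplied by $t^{-4}$ under the action. So
$F(x)\theta$ descends to $Y$ for each binary quartic $F$, and
$h^0(\Omega^1_Y)\geq5$. On the other hand, the dense open subset
$\C\times G/\Gamma\subset Y$ is a holomorphic image of some $\C^N$. By
interpolation, $Y$ contains a dense entire curve.
\end{example}

\section{First integrals of meromorphic vector fields}\label{sec:int}

\begin{definition}
Let $S$ be a complex manifold of dimension $\ell+1$, and $\delta\neq0$ a
meromorphic vector field on $S$. A {\bf transverse form} of weight $M$ is a
holomorphic function $s\not\equiv0$ on the total space of $\Lambda^\ell TS$
which, over a general point of $S$, is the $M$-th power of an $\ell$-form
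$\sigma$ with $\iota_\delta\sigma=0$.
\end{definition}

The $\ell$-forms killed by $\delta$ form a line at a general point. So the
ratio of two transverse forms of the same weight is a meromorphic function on
$S$. Also, $|s|^{2/M}=\ii^{\ell^2}\sigma\wedge\bar\sigma$ defines a measure on
each $\ell$-dimensional submanifold.

\begin{proposition}\label{integral}
Let $s_1,s_2$ be transverse forms of weight $M$. Assume that either
\begin{enumerate}
\item[(a)] $S$ is compact, or
\item[(b)] there is a proper surjective holomorphic map $p:S\to\C$ such that
the integrals $\int_{p^{-1}(z)}|s_i|^{2/M}$, $i=1,2$, are bounded for $z$
outside a discrete set.
\end{enumerate}
Then $\delta(s_1/s_2)=0$.
\end{proposition}

\begin{proof}
The pairs $(\sigma_1,\sigma_2)$ with $\sigma_i^M=s_i$ form an analytic subset
of $(\Omega^\ell_S)^{\oplus2}$, finite and surjective over $S$. Replace $S$ by
a resolution of a component which dominates $S$. The hypotheses are preserved,
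and now $s_i=\sigma_i^M$ with $\sigma_i$ holomorphic $\ell$-forms. For
$\sigma=\sigma_i$ we have
\begin{equation}\label{ddc}
\ii\partial\bar\partial\big(\ii^{\ell^2}\sigma\wedge\bar\sigma\big)
=\ii^{(\ell+1)^2}d\sigma\wedge d\bar\sigma\ \geq0 .
\end{equation}
In case (a), Stokes' theorem gives $d\sigma=0$.

In case (b), the critical values of $p$ form a discrete set. Outside this set,
the function
\[
N(z)=\int_{p^{-1}(z)}\ii^{\ell^2}\sigma\wedge\bar\sigma
\]
is smooth, and $\ii\partial\bar\partial N$ is the fibre integral of
\eqref{ddc}. Thus $N$ is bounded and subharmonic outside a discrete set. It
extends to a bounded subharmonic function on $\C$, so it is constant. Again
$d\sigma=0$.

Write $\sigma_1=\varphi\sigma_2$. Then $d\varphi\wedge\sigma_2=0$. Contracting
with $\delta$ gives $\delta(\varphi)=0$, and $s_1/s_2=\varphi^M$.
\end{proof}

\begin{corollary}\label{along}
Let $\Sigma$ be a compact manifold of dimension $k$, let $E$ be a bundle on
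$\Sigma$ with semiample dual, and let $\alpha:T\Sigma\to E$ be generically
injective. Let $\xi\in H^0(\Sigma,E)$ be a non-zero section lying in the image
of $\alpha$ at a general point. Then the meromorphic map
$y\mapsto\gamma(\alpha T_y\Sigma)$ is constant along the vector field
$\delta=\alpha^{-1}\xi$.
\end{corollary}

\begin{proof}
All $\eta\in\Lambda^{k-1}T\Sigma$ are decomposable. For $\rho\in\cR_k$, the
function $\eta\mapsto\rho(\xi\wedge\alpha\eta)$ is holomorphic, and it is
either zero or a transverse form. The ratios of these functions are the affine
coordinates of $\gamma(\alpha T_y\Sigma)$. Apply Proposition \ref{integral}(a).
\end{proof}

\section{The proof of the flatness theorem}\label{sec:flat}

Let $Y,E,\alpha$ be as in Theorem \ref{flat}, and let $f:\C\to Y$ be Zariski
dense.

\begin{definition}
A {\bf flat fibration} of rank $r$ on a model $Y'$ is a surjective holomorphic
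map $\pi:Y'\to W$ to a compact manifold, with connected fibres, together with
an $r$-dimensional space $\g\subset H^0(Y',E)$ such that
$\alpha(\ker d\pi_y)=\g(y)$ for general $y$.
\end{definition}

The identity map is a flat fibration of rank $0$. Choose a flat fibration of
the largest possible rank $r$, and denote its total space again by $Y$. We must
prove that $r=n$. Suppose that $r<n$, so that $\dim W>0$. We shall construct a
flat fibration of larger rank.

\subsection{Differentials on the base}

After modifying $W$ and $Y$, we may assume that there is a simple normal
crossing divisor $D\subset W$ with two properties. Over
$W^\circ=W\setminus D$ the map $\pi$ is a submersion, and $\alpha$ is injective
at a general point of each fibre over $W^\circ$. Use Lemma \ref{basic}(b) to
write $E=(\g\otimes\cO)\oplus Q$, and let $\pr:E\to Q$ be the projection.

\begin{lemma}\label{descend}
There is a holomorphic map $\Psi:TW^\circ\to V^*$ such that
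\[
\Psi(d\pi(u))=\Phi(\pr\alpha(u)).
\]
It vanishes only on the zero section. Its components extend to sections of
$S^m\Omega^1_W(\log D)$.
\end{lemma}

\begin{proof}
Over $W^\circ$, the map $\pr\circ\,\alpha$ kills $\ker d\pi$. Hence a vector in
$T_wW^\circ$ defines a section of $Q$ over the compact connected fibre
$\pi^{-1}(w)$. The value of $\Phi$ on this section is constant, and this
defines $\Psi$. If the vector is non-zero, the section is non-zero at the
points where $\alpha$ is injective.

Let $D_1$ be a component of $D$. Some component of $\pi^{-1}(D_1)$ dominates
$D_1$. Through its general point passes a germ of a submanifold on which $\pi$
has the form $(x_1,x_2,\dots)\mapsto(x_1^e,x_2,\dots)$, in coordinates $w_i$
with $D_1=\{w_1=0\}$. Write a component of $\Psi$ as
\[
\sum_I a_I(w)\,(dw_1/w_1)^{i_1}dw_2^{i_2}\cdots.
\]
Its pullback to $Y$ is holomorphic, so each $a_I(x_1^e,x_2,\dots)$ is
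holomorphic. Hence $a_I$ extends across a general point of $D_1$. Hartogs'
theorem finishes the proof.
\end{proof}

Put
\[
g=\pi\circ f,\qquad h=\Psi(g')=\Phi(\pr\alpha(f')).
\]
The last expression shows that $h:\C\to V^*$ is entire. It is not identically
zero, since $g$ is Zariski dense in $W$. Replacing $f(z)$ by $f(e^z)$ replaces
$h(z)$ by $e^{mz}h(e^z)$, which is periodic and non-constant. So we may assume
that {\em $h$ is not a polynomial}.

Let $\overline{V^*}$ be the projective completion of $V^*$, and set
\[
b_j=(h,h',\dots,h^{(j)}):\C\to(\overline{V^*})^{j+1}.
\]
Let $B_j$ be the Zariski closure of $b_j(\C)$, and $R_j\subset W\times B_j$ the
Zariski closure of $(g,b_j)(\C)$. Both are irreducible, and $R_j$ surjects onto
$W$ and onto $B_j$. Put $d_j=\dim R_j-\dim B_j$. Since
$R_{j+1}\subset R_j\times_{B_j}B_{j+1}$, the sequence $d_j$ is non-increasing.

\begin{lemma}\label{nevanlinna}
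For all $j$ we have $d_j>0$.
\end{lemma}

\begin{proof}
Suppose that $d_j=0$. Then $R_j$ is generically finite over a projective
variety, so $R_j$ and its image $W$ are Moishezon. For every meromorphic
function $\varphi$ on $W$, the function $\varphi\circ g$ is algebraic over the
field generated by the components of $h,\dots,h^{(j)}$. After further
modifications, which do not change $h$, we may assume that $W$ is projective.

We use standard Nevanlinna theory (\cite{Ha}). All estimates hold for radii $t$
outside a set of finite measure. Let $T(t)$ be the sum of the characteristic
functions of the components of $h$. The derivatives of these components have
characteristic $O(T(t)+\log t)$. A root of a monic polynomial with meromorphic
coefficients has characteristic at most the sum of those of the coefficients,
up to $O(1)$. Therefore
\[
T(t,\varphi\circ g)=O(T(t)+\log t).
\]

Near each point of $W$, the bundle $\Omega^1_W(\log D)$ has a frame of forms
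$d\varphi/\varphi$ with $\varphi$ rational. By Lemma \ref{descend} and
compactness, there are finitely many rational functions $\varphi_\nu$ with
\[
|h|\leq C\sum_\nu
\left|\frac{(\varphi_\nu\circ g)'}{\varphi_\nu\circ g}\right|^m .
\]
As $h$ has no poles, the logarithmic derivative lemma gives
$T(t)=O(\log^+T(t)+\log t)$. Hence $T(t)=O(\log t)$, and $h$ is a polynomial.
This is a contradiction.
\end{proof}

\subsection{The minimal family}

Fix $j$ such that $d_j=d_{j+1}=:d$, and write $b=b_{j+1}$, $B=B_{j+1}$,
$R=R_{j+1}$. Let
\[
S_W=\{(w,z)\in W\times\C\ :\ (w,b(z))\in R\}.
\]

\begin{lemma}\label{field}
Let $z_0\in\C$ be outside a suitable discrete set. Near $(g(z_0),z_0)$, the set
$S_W$ is a manifold of dimension $d+1$. It carries there a holomorphic tangent
vector field $(u,\partial_z)$ such that $\Psi(u)=h(z)$ and $u(g(z),z)=g'(z)$.
\end{lemma}

\begin{proof}
Let $\overline{TW}$ be the fibrewise projective completion of $TW$, and
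$\cT\subset\overline{TW}\times B$ the Zariski closure of $(g',b)(\C)$. Denote a
general point of $\cT$ by $(u,c_0,\dots,c_{j+1})$, where $u\in T_wW$ and
$c_i\in V^*$. Consider the conditions
\begin{enumerate}
\item[(i)] $\Psi(u)=c_0$;
\item[(ii)] the vector $(u,c_1,\dots,c_{j+1})$ is tangent to $R_j$ at
$(w,c_0,\dots,c_j)$.
\end{enumerate}
They are given by meromorphic equations and hold along the curve $(g',b)$. So
they hold at a general point of $\cT$.

By (i) and Lemma \ref{descend}, the surjection $\cT\to R$ is generically
finite. Choose $z_0$ such that it is a local biholomorphism at $(g',b)(z_0)$.
We also require that $R\to B$ and $R_j\to B_j$ be submersions of manifolds near
the images of this point. The local inverse of $\cT\to R$ defines $u$ on $S_W$,
with $\Psi(u)=h(z)$ and $u(g(z),z)=g'(z)$.

Since $b_j'=(h',\dots,h^{(j+1)})$, condition (ii) says that $(u,\partial_z)$ is
tangent to $\{(w,z):(w,b_j(z))\in R_j\}$. This set contains $S_W$. Near
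$(g(z_0),z_0)$ both are manifolds of dimension $d+1$, so they coincide there.
\end{proof}

Let $\cS\subset Y\times B$ be the closure of the preimage of
$R\cap(W^\circ\times B)$. It is a subvariety, because the fibres of $\pi$ over
$W^\circ$ are smooth and connected. It surjects onto $Y$ and contains the curve
$(f,b)$. For general $c\in B$, the fibre $\cS_c\subset Y$ has pure dimension
$k=r+d$, and $k>r$ by Lemma \ref{nevanlinna}. At a general point
$(y,c)\in\cS$, put
\[
P_{y,c}=\alpha(T_y\cS_c)\subset E_y,\qquad \gamma_\cS(y,c)=\gamma(P_{y,c}).
\]
Then $\gamma_\cS$ is a meromorphic map on $\cS$. It is holomorphic near
$(f,b)(z_0)$ for $z_0$ outside a discrete set. Indeed, it suffices that
$\alpha$ be injective at $f(z_0)$, that $g(z_0)\in W^\circ$, and that $R\to B$
be a submersion of manifolds near $(g,b)(z_0)$. We fix such a $z_0$, for which
Lemma \ref{field} also holds.

\begin{proposition}\label{constant}
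The map $\gamma_\cS$ is constant.
\end{proposition}

\begin{proof}
{\bf Step 1: the fibres of $\pi$.}
For general $c$, all sections in $\g$ lie in $\alpha(T\cS_c)$ at the general
points of $\cS_c$. Apply Corollary \ref{along} to resolutions of the components
of $\cS_c$. It shows that $d\gamma_\cS$ vanishes on $\ker d\pi$. Thus
$\gamma_\cS$ is constant on the general fibres of $\cS\to R$.

\smallskip
{\bf Step 2: a global vector field.}
Let $S=\{(y,z)\in Y\times\C:(y,b(z))\in\cS\}$. Near $(f(z_0),z_0)$ it is the
preimage of $S_W$, a manifold of dimension $k+1$. There the vector $u$ of Lemma
\ref{field} has a unique lift $\tilde u\in TY$ with $\alpha(\tilde u)\in Q$.
The field $(\tilde u,\partial_z)$ is tangent to $S$, and
$\Phi(\alpha\tilde u)=h(z)$.

Consider the analytic set
\[
\{(v,z)\in E\times\C\ :\ v\in E_y,\ (y,z)\in S,\ \Phi(v)=h(z)\}.
\]
It is finite over $S$ and proper over $\C$, because $\Phi$ is proper. Take an
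irreducible component containing the graph of $\alpha\tilde u$, and let $S'$ be
a resolution of this component. Then $\dim S'=k+1$, and the map $z:S'\to\C$ is
proper and surjective. Let $q:S'\to Y$ be the projection. The tautological
vector $v$ is a {\em holomorphic} section of $E$ over all of $S'$.

On a non-empty open set, the map $(\alpha\circ dq,dz):TS'\to E\oplus\cO$ is
injective and its image contains $(v,1)$. So the same holds at a general point
of $S'$. Hence $(\tilde u,\partial_z)$ extends to a meromorphic vector field
$\delta$ on $S'$, with $\alpha\,dq(\delta)=v$ and $dz(\delta)=1$.

\smallskip
{\bf Step 3: Liouville's theorem.}
The bundle map
\[
\beta=\alpha\circ dq-v\otimes dz:\ TS'\to E
\]
is holomorphic, although $\delta$ may have poles. At a general point its kernel
is $\C\delta$ and its image is $P_{q,b(z)}$. For $\rho\in\cR_k$, set
\[
s_\rho(\eta)=\rho(\Lambda^k\beta(\eta)),\qquad\eta\in\Lambda^kTS'.
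\]
This makes sense because every such $\eta$ is decomposable. Each non-zero
$s_\rho$ is a transverse form of weight $M=m^k$. The ratios of the $s_\rho$ are
the affine coordinates of $\gamma_\cS(q,b(z))$.

On a fibre $S'_z$ we have $\beta=\alpha\circ dq$. Let $\omega_Y$ be a Hermitian
form on $Y$. Since $\operatorname{Gr}_k(TY)$ is compact,
$|s_\rho|^{2/M}\leq C\,q^*\omega_Y^k$ on $S'_z$, with $C$ independent of $z$.
For $z$ outside a discrete set, $b(z)$ is a general point of $B$, and $q$ maps
$S'_z$ to $\cS_{b(z)}$ with degree bounded independently of $z$. The general
fibres $\cS_c$ have bounded volume by Barlet's theorem. So the integrals
$\int_{S'_z}|s_\rho|^{2/M}$ are bounded. By Proposition \ref{integral}(b),
$\gamma_\cS(q,b(z))$ is constant along $\delta$.

\smallskip
{\bf Step 4: minimality.}
For $z$ near $z_0$, the vectors $f'(z)$ and $\tilde u(f(z),z)$ both project to
$g'(z)$. Hence they differ by a vector in $\ker d\pi$. By Steps 1 and 3,
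$\gamma_\cS(f(z),b(z))$ is a constant $\gamma_0$. By Step 1, the closure of
$\gamma_\cS^{-1}(\gamma_0)$ contains the fibres of $\cS\to R$ over the points
$(g,b)(z)$, for $z$ near $z_0$. These points are Zariski dense in $R$, so the
union of these fibres is Zariski dense in $\cS$. Therefore
$\gamma_\cS\equiv\gamma_0$.
\end{proof}

\subsection{A larger flat fibration}

On a suitable resolution of $\cS$, the spaces $P_{y,c}$ extend to a subbundle
$P\subset E$ of rank $k$. By Proposition \ref{constant} and Lemma
\ref{trivial}, $P$ has a global frame $e_1,\dots,e_k$ on a finite \'etale cover
$\widehat\cS$ of this resolution.

The frame maps $\widehat\cS$ to the total space of $E^{\oplus k}\to Y$. Its
image $Y'$ is a compact subvariety surjecting onto $Y$. By Lemma
\ref{basic}(c), $Y'$ is a finite \'etale cover of $Y$. The $k$ tautological
sections span a $k$-dimensional space $\g'\subset H^0(Y',E)$.

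Let $\widehat\cS\to\widehat B\to B$ be the Stein factorization. For general
$a\in\widehat B$, the fibre over $a$ maps onto a $k$-dimensional subvariety
$Z_a\subset Y'$, and $\alpha(T_yZ_a)=\g'(y)$ at its general point $y$. A general
point of $Y'$ lies on some such $Z_a$. Hence, on the open set $Y'_0$ where
$\alpha$ is injective, $\alpha^{-1}(\g'\otimes\cO)$ is an integrable subbundle
of rank $k$. Each $Z_a\cap Y'_0$ is closed, irreducible and tangent to this
foliation, so it is a leaf. Thus two of these sets are equal or disjoint.

By Barlet's theorem, the cycles $Z_a$, taken with a constant multiplicity,
define a meromorphic map from $\widehat B$ to the cycle space of $Y'$. Let $W'$
be its image, and $I\subset Y'\times W'$ the incidence variety. The map
$I\to Y'$ is surjective and generically injective, hence bimeromorphic.
Resolving $I\to W'$, we obtain a flat fibration of rank $k>r$ on a model of
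$Y$. This contradicts the choice of $r$, and Theorem \ref{flat} is proved.
\hfill$\blacksquare$

\section{The proofs of the main results}\label{sec:main}

Let $X$ have semiample cotangent bundle, and let $Z\subset X$ be the Zariski
closure of an entire curve. Apply Theorem \ref{flat} to a resolution of $Z$,
with $E$ the pullback of $TX$. We obtain a compact manifold $Y$ with a Zariski
dense entire curve, a generically finite surjection $\mu:Y\to Z$, and a space
$\g\subset H^0(Y,\mu^*TX)$ such that
\begin{equation}\label{frame}
\dim\g=\dim Z,\qquad d\mu(T_yY)=\g(y)\ \text{ for general }y.
\end{equation}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{GGL}]
Let $n=\dim X$ and $E=TX$. Call a holomorphic germ $\lambda:(\C,0)\to X$
{\bf straight} if $\Phi(\lambda')$ is a non-zero constant. Let
$\cN\subset\PP(TX)$ be the Zariski closure of the set of tangent directions of
all straight germs.

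Take $Z$ as above and $0\neq\xi\in\g$. Near a general point of $Y$, the
integral curves of $d\mu^{-1}(\xi)$ map to straight germs, by \eqref{frame} and
Lemma \ref{basic}(a). So the projection of $\cN$ to $X$, which is a closed
analytic set, contains $Z$. It remains to show that this projection is not all
of $X$.

Suppose that a component of $\cN$ surjects onto $X$. Let
$N\subset TX\setminus0$ be the cone over it, and $p:N\to X$ the projection.
Let $\lambda$ be a straight germ such that $v=\lambda'(0)$ is a smooth point of
$N$ and lies over no other component of $\cN$. Then the curve $\lambda'$ stays
in $N$, and its velocity $\delta\in T_vN$ satisfies
\begin{equation}\label{spray}
dp(\delta)=v,\qquad d\Phi(\delta)=0.
\end{equation}
The directions of such $v$ are Zariski dense in our component. The solvability
of \eqref{spray} is invariant under scaling, and at general points it is
expressed by meromorphic equations. So \eqref{spray} is solvable for general
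$v\in N$. The solution is unique, since $(p,\Phi)$ is finite. It defines a
meromorphic vector field $\delta$ tangent to the fibres of $\Phi$.

Replace $N$ by a resolution. The map $\Phi:N\to V^*\setminus0$ is proper. Take
a general point $v_0\in N$, and let $\Sigma$ be the connected component of the
fibre of $\Phi$ through $v_0$. It is a compact manifold of some dimension
$k\geq1$, with trivial normal bundle. At $v_0$, the map $p$ is a submersion and
$p|_\Sigma$ is an immersion. Choose global sections $\nu_1,\dots,\nu_{n-k}$ of
the normal bundle whose images under $dp$ at $v_0$ form a basis of $TX$ modulo
$dp(T\Sigma)$.

For $\tau\in H^0(X,K_X^{M})$ and $\eta\in\Lambda^{k-1}T\Sigma$, put
\[
s_\tau(\eta)=
\tau\big(v\wedge dp(\eta)\wedge dp(\nu_1)\wedge\dots\wedge dp(\nu_{n-k})\big).
\]
Here $v$ is the tautological section of $p^*TX$, and the $\nu_i$ are lifted
locally to $TN$. The result does not depend on the lifts, because
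$v=dp(\delta)$ and $\Lambda^{k+1}T\Sigma=0$. So $s_\tau$ is holomorphic, and it
is either zero or a transverse form for $\delta|_\Sigma$.

As $X$ is of general type, we can fix $M$ in advance so that the ratios
$\tau/\tau_0$ give local coordinates at $p(v_0)$, for some $\tau_0$ not
vanishing there. We have $s_\tau/s_{\tau_0}=p^*(\tau/\tau_0)$. Proposition
\ref{integral}(a) now gives $d(\tau/\tau_0)(v_0)=0$ for all $\tau$. Thus
$v_0=0$, which is absurd.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{BO}]
(a) We may take $Y$ projective. By Lemma \ref{basic}(b), there is a retraction
$\mu^*TX\to\g\otimes\cO$. Composing it with $d\mu$, we get $\dim Y$ holomorphic
1-forms on $Y$ which are independent at a general point. So the Albanese map
$Y\to A$ is generically finite onto its image. It is surjective, since by the
Bloch--Ochiai theorem the Zariski closure of an entire curve in an abelian
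variety is a translate of an abelian subvariety.

Let $Y\to A'\to A$ be the Stein factorization. A variety finite and surjective
over an abelian variety has no Zariski dense entire curve if its Kodaira
dimension is positive (\cite[Main Theorem]{NWY}). If it is normal and its
Kodaira dimension is zero, it is an abelian variety
(\cite[Theorem 26]{Ka2}). So $A'$ is an abelian variety birational to $Y$.
Finally, $X$ contains no rational curves, because $\PP^1$ has no non-zero
symmetric differentials. Therefore the rational map $A'\dashrightarrow X$ is a
morphism.

(b) Take $V=H^0(X,S^m\Omega^1_X)$. On each $T_xX$, the map $\Phi$ is
$v\mapsto v^m$ followed by a linear injection. So it is an immersion away from
$0$, and $\Phi^{-1}(c)\to X$ is unramified for $c\neq0$.

Let $\xi_1,\dots,\xi_k$ be a basis of $\g$, and let $Z'\subset(TX)^{\oplus k}$
be the image of $Y$ under $(\xi_1,\dots,\xi_k)$. The values $\Phi(\xi_i)$ are
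non-zero constants. Hence $Z'\to X$ is unramified, that is, locally a closed
embedding. The tautological sections of $TX$ over $Z'$ are holomorphic, and by
\eqref{frame} they are tangent to $Z'$ at a general point. So they are
holomorphic vector fields on the reduced space $Z'$. They are independent at
every point, and their flows preserve the singular locus. As $k=\dim Z'$, this
locus is empty. Thus $Z'$ is parallelizable, and $Z'\to X$ is an immersion with
image $Z$.

(c) The action of $G$ trivializes $TX$, so the elements of $\g$ are constant
vectors in $\operatorname{Lie}G$. By \eqref{frame}, $\g$ is exactly the space
of those fundamental vector fields which are tangent to $Z$. Hence it is a Lie
subalgebra. The corresponding connected subgroup preserves $Z$, and all its
orbits in $Z$ have dimension $\dim Z$. So $Z$ is smooth, the orbits are open in
$Z$, and there is only one.
\end{proof}

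\begin{proof}[\normalfont\bfseries Proof of Corollary \ref{irreg}]
Let $V=H^0(Y,\Omega^1_Y)$ and $E=V^*\otimes\cO$, and let $\alpha:TY\to E$ be
the evaluation map. It is generically injective, and its image spans $V^*$.
Sections of $E$ on any model are constant. If $Y$ had a Zariski dense entire
curve, Theorem \ref{flat} would put the image of $\alpha$ in a subspace of
$V^*$ of dimension $\dim Y$. This is impossible when $\dim V>\dim Y$.
\end{proof}

\begin{remark}
Let $X$ be projective with semiample cotangent bundle. By Theorem \ref{BO}(a),
the Zariski closure of the union of all entire curves equals the Zariski
closure of the union of all non-constant images of abelian varieties, as
predicted by Lang \cite{La}. The same argument shows that a projective manifold
with a Zariski dense entire curve and a generically finite map onto a
subvariety of $X$ has Kodaira dimension zero.
\end{remark}

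\begin{remark}
The proof depends on the properness of $\Phi$, which makes the section $v$ in
Proposition \ref{constant} holomorphic. It does not apply when $\Omega^1_X$ is
only nef or only big. Also, if $X$ is not projective and no $S^m\Omega^1_X$ is
globally generated, we obtain \eqref{frame}, but we do not prove that $Z$ is
the image of a parallelizable manifold.
\end{remark}

\end{document}
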